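\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IM}{\mathbb{M}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Cr}{\mathrm{C}^*_{\mathrm{r}}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\rr}{\mathrm{r}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
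\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\title[Close $\Cs$-algebras as Banach spaces]{Close separable $\Cs$-algebras need not be isomorphic as Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct separable $\Cs$-algebras that are arbitrarily close in the Kadison--Kastler metric but are not isomorphic as Banach spaces, nor even bi-Lipschitz homeomorphic. There are continuum many of them, and they can be taken unital and simple. This answers the Kadison--Kastler isomorphism problem in the negative even when the multiplication and the linear structure are both forgotten.
\end{abstract}
\maketitle

\section{Introduction}
The \emph{Kadison--Kastler distance} $d(A,B)$ between $\Cs$-algebras $A,B\subset\IB(\cH)$ is the Hausdorff distance between their unit balls. Its complete version is $d_{\cb}(A,B):=\sup_n d(\IM_n(A),\IM_n(B))$. The basic problem, which goes back to \cite{kk}, is whether sufficiently close algebras are isomorphic. They are for separable nuclear $\Cs$-algebras (\cite{cssww}) and, by a recent result, for von Neumann algebras (\cite{oai1}). In the opposite direction, Choi and Christensen (\cite{cc}) found arbitrarily close $\Cs$-algebras that are not $*$-isomorphic. Their algebras are non-separable and completely order isomorphic. Close separable $\Cs$-algebras that are not unitarily conjugate are constructed in \cite{oai2}, which leaves abstract isomorphism aside. These examples do not decide whether closeness preserves at least the underlying Banach space, with or without separability. We show that it does not.

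\begin{thm}\label{thm:1}
There is a unital separable exact $\Cs$-algebra $A$ on a separable Hilbert space $\cH$ with the following property. For every $\ve>0$ there is a family $(A_\alpha)_{\alpha\in\fA}$, $|\fA|=2^{\aleph_0}$, of unital separable $\Cs$-subalgebras of $\IB(\cH)$ such that
\begin{enumerate}
\item[(i)] $d_{\cb}(A,A_\alpha)<\ve$ and $d_{\cb}(A_\alpha,A_\beta)<\ve$ for all $\alpha,\beta\in\fA$;
\item[(ii)] for every separable Banach space $X$, there are at most countably many $\alpha\in\fA$ for which $A_\alpha$ is isomorphic to a complemented subspace of $X$.
\end{enumerate}
\end{thm}

All the algebras can moreover be taken simple and purely infinite (see Section~\ref{sec:4}). Since (ii) is a statement about complemented subspaces, it has a nonlinear consequence.

\begin{cor}\label{cor}
For every $\ve>0$ there are continuum many unital separable $\Cs$-algebras on a separable Hilbert space, at mutual distance less than $\ve$, no two of which are bi-Lipschitz homeomorphic. In particular, no two of them are isomorphic as Banach spaces.
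\end{cor}

The obstruction we start from concerns completely bounded maps only. Our second theorem turns it into an obstruction to bounded maps. Throughout, $\otimes$ between $\Cs$-algebras is the minimal tensor product. Let $D$ be a unital $\Cs$-algebra with a tracial state $\tau$. For a bounded linear map $T\colon B\otimes D\to B'\otimes D$ and a unitary $u\in\cU(D)$, we define $T[u]\colon B\to B'$ by
\[
T[u](x):=(\id\otimes\tau)\bigl(T(x\otimes u)(1\otimes u^*)\bigr).
\]

\begin{thm}\label{thm:2}
There is a unital separable exact $\Cs$-algebra $D$ with a tracial state $\tau$ such that the following holds. For every $\delta>0$ there are $u_1,\ldots,u_r\in\cU(D)$ such that, for any $\Cs$-algebras $B,B'$ and any bounded linear map $T\colon B\otimes D\to B'\otimes D$, there is a linear map $S\colon B\to B'$ with
\[
\|S\|_{\cb}\le\|T\|\quad\mbox{and}\quad
\Bigl\|S-\frac1r\sum_{j=1}^rT[u_j]\Bigr\|\le\delta\|T\|.
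\]
\end{thm}

Averaging over a copy of $\IM_d$ is a familiar way to control $\|S\otimes\id_{\IM_d}\|$. What matters here is that one finite sequence serves for all $d$ and all $T$.

Several ideas are borrowed. The Pytlik--Szwarc deformation (\cite{ps,bot}) is combined with Fell's absorption and a sequence algebra in \cite{oai2} to produce close $\Cs$-algebras. We do the same, with finite-dimensional representations in place of one of the regular representations. The continuum of operator spaces in Lemma~\ref{lem:far} is modeled on the work of Junge and Pisier (\cite{jp}). Conclusion (ii) is of the type first obtained for Banach spaces by Johnson and Szankowski (\cite{js}). The telescoping averages in the proof of Theorem~\ref{thm:2} come from the counterexamples to the approximation problem (\cite{enflo,davie,szankowski}); see also \cite{lds} for telescoping estimates on groups.

\section{Proof of Theorem~\ref{thm:1}}\label{sec:2}
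In this section we take Theorem~\ref{thm:2} for granted. We refer to \cite{bo} for the permanence properties of exactness.

Let $\IF$ be the free group on $g_1,g_2,\ldots$ and $\lambda$ its left regular representation. For a unitary representation $\sigma$ of $\IF$, the unitary $W_\sigma\colon\delta_g\otimes\xi\mapsto\delta_g\otimes\sigma(g)\xi$ conjugates $\lambda\otimes1$ to $\lambda\otimes\sigma$. This is Fell's absorption principle. In particular,
\begin{equation}\label{eq:free}
\Bigl\|\sum_{i=1}^m\lambda(g_i)\otimes\sigma(g_i)\Bigr\|
=\Bigl\|\sum_{i=1}^m\lambda(g_i)\Bigr\|\le2\sqrt m.
\end{equation}

By Haagerup and Thorbj{\o}rnsen (\cite{ht}), there are unitary representations $\pi_k\colon\IF\to\cU(\IM_{n(k)})$ such that $\|\pi_k(x)\|\to\|\lambda(x)\|$ for every $x\in\IC\IF$. We fix such a sequence. For every exact $\Cs$-algebra $E$ and every finitely supported family $(e_g)_{g\in\IF}$ in $E$, one has
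\begin{equation}\label{eq:strong}
\lim_k\Bigl\|\sum_g\pi_k(g)\otimes e_g\Bigr\|
=\Bigl\|\sum_g\lambda(g)\otimes e_g\Bigr\|.
\end{equation}
Indeed, $\Cr\IF$ embeds into $Q:=\prod\IM_{n(k)}/\bigoplus\IM_{n(k)}$, and by exactness the norm in $Q\otimes E$ is the limit superior of the norms in $\IM_{n(k)}\otimes E$. The same is true along every subsequence. Formula \eqref{eq:strong} also holds for the conjugate representations $\bar\pi_k$.

The next lemma is known (\cite{ps,bot}). We recall the proof in the form given in \cite{oai2}.

\begin{lem}\label{lem:ps}
For $0<t\le1/2$ there is a unitary representation $\sigma$ of $\IF$ on $\ell_2\IF$ such that $\sigma(g)-\lambda(g)$ has finite rank and norm at most $5t$ for every $g\in\IF$, and $\ip{\sigma(g_i)\delta_e,\delta_e}=t$ for every $i$.
\end{lem}
\begin{proof}
Put $s:=(1-t^2)^{1/2}$, $\xi_e:=\delta_e$, and $\xi_x:=t\xi_{x^-}+s\delta_x$ for $x\ne e$, where $x^-$ is the reduced word $x$ without its last letter. These vectors are total and satisfy $\ip{\xi_x,\xi_y}=t^{|x^{-1}y|}$. Hence $\sigma(g)\xi_x:=\xi_{gx}$ defines a unitary representation with the required coefficients.

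Let $e=h_0,\ldots,h_n=g$ be the geodesic from $e$ to $g$. The operator $\sigma(g)\lambda(g)^*$ fixes $\delta_y$ for every $y$ off this geodesic. It sends $\delta_{h_i}$ to $s\xi_{h_i}-t\delta_{h_{i+1}}$ for $i<n$, and $\delta_g$ to $\xi_g$. So its matrix on the geodesic has diagonal entries in $[1-t^2,1]$ and $(i,j)$ entries of modulus at most $t^{|i-j|}$. This gives $\|\sigma(g)\lambda(g)^*-1\|\le t^2+2t/(1-t)\le5t$.
\end{proof}

We fix $0<t\le1/2$ and $\sigma$ as in the lemma. The $\Cs$-algebra $\cT:=\Cr\IF+\IK(\ell_2\IF)$ contains $\sigma(\IF)$. It is exact, being a split extension of exact $\Cs$-algebras. We represent the algebra $D$ of Theorem~\ref{thm:2} unitally and faithfully, with infinite multiplicity, on a separable Hilbert space $\cK$.

\begin{defn}
For $\alpha\subset\IN$ and $g\in\IF$, define $\rho_\alpha(g)\in\prod_k(\IM_{n(k)}\otimes\cT)$ by
\[
\rho_\alpha(g)_k:=
\begin{cases}
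\pi_k(g)\otimes\sigma(g)&\mbox{if }k\in\alpha,\\
\pi_k(g)\otimes\lambda(g)&\mbox{if }k\notin\alpha.
\end{cases}
\]
Let $B_\alpha$ be the $\Cs$-algebra generated by $\rho_\alpha(\IF)$ and the $c_0$-direct sum $J:=\bigoplus_k(\IM_{n(k)}\otimes\cT)$. We put $A_\alpha:=B_\alpha\otimes D$, acting on
\[
\cH:=\bigoplus_k\cH_k,\qquad\cH_k:=\IC^{n(k)}\otimes\ell_2\IF\otimes\cK.
\]
\end{defn}

The algebra $A:=A_\emptyset$ does not depend on $t$. It is exact, because $B_\emptyset$ is a split extension of $\Cr\IF$ by $J$, by Fell's absorption principle.

Let $q_N$ be the projection onto $\bigoplus_{k>N}\cH_k$. It belongs to the center of every $A_\alpha$, and $(1-q_N)A_\alpha$ does not depend on $\alpha$. For $x=\sum_g g\otimes d_g$ in the algebraic tensor product $\IC\IF\odot\IM_n(D)$, we write
\[
\rho_\alpha(x):=\sum_g\rho_\alpha(g)\otimes d_g
\quad\mbox{and}\quad
\|x\|_{\rr}:=\Bigl\|\sum_g\lambda(g)\otimes d_g\Bigr\|.
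\]
We say that $a\in\IM_n(A_\alpha)$ \emph{has tail} $x$ if $q_Na=q_N\rho_\alpha(x)$ for all large $N$. The elements that have a tail form a dense $*$-subalgebra of $\IM_n(A_\alpha)$.

\begin{lem}\label{lem:close}
For all $\alpha,\beta\subset\IN$ and $x\in\IC\IF\odot\IM_n(D)$, one has
\[
\lim_N\|q_N\rho_\alpha(x)\|=\|x\|_{\rr}
\quad\mbox{and}\quad
\lim_N\|q_N(\rho_\alpha(x)-\rho_\beta(x))\|\le10t\|x\|_{\rr}.
\]
Moreover, $d_{\cb}(A_\alpha,A_\beta)\le10t$.
\end{lem}
\begin{proof}
We apply \eqref{eq:strong} with $E=\cT\otimes\IM_n(D)$. By Fell's absorption principle, the norms of $\sum_g\pi_k(g)\otimes\sigma(g)\otimes d_g$ and $\sum_g\pi_k(g)\otimes\lambda(g)\otimes d_g$ both converge to $\|x\|_{\rr}$. The norm of their difference converges to
\[
\Bigl\|\sum_g\lambda(g)\otimes(\sigma(g)-\lambda(g))\otimes d_g\Bigr\|
\le2\|W_\sigma-W_\lambda\|\,\|x\|_{\rr}\le10t\|x\|_{\rr}.
\]
This proves the two formulas.

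Now suppose that $a\in\IM_n(A_\alpha)$ has tail $x$ and $\|a\|<1$. Then $\|x\|_{\rr}<1$. Hence, for large $N$, the element
\[
b:=(1-q_N)a+q_N\rho_\beta(x)\in\IM_n(A_\beta)
\]
satisfies $\|b\|\le1$ and $\|a-b\|\le10t$. The last assertion follows by density and symmetry.
\end{proof}

\begin{lem}\label{lem:far}
There is an infinite subset $I\subset\IN$ with the following property. Let $\alpha,\beta\subset I$ be such that $\beta\setminus\alpha$ is infinite, and let $m\in\IN$. If a linear map $S\colon B_\alpha\to B_\beta$ satisfies $\|S(\rho_\alpha(g_i))-\rho_\beta(g_i)\|\le t/2$ for $i=1,\ldots,m$, then $\|S\|_{\cb}\ge t\sqrt m/6$.
\end{lem}
\begin{proof}
We choose $I=\{k_1<k_2<\cdots\}$ inductively so that
\[
\Bigl\|\sum_{i=1}^m\bar\pi_{k_p}(g_i)\otimes\pi_{k_q}(g_i)\otimes\sigma(g_i)\Bigr\|\le3\sqrt m
\quad\mbox{if }p\ne q\mbox{ and }m\le\max\{p,q\}.
\]
At each step there are finitely many new conditions. They hold for every sufficiently large new index by \eqref{eq:free} and \eqref{eq:strong}, applied to $(\pi_k)_k$ and $(\bar\pi_k)_k$ with $E$ a matrix algebra over $\cT$.

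Take $k=k_p\in\beta\setminus\alpha$ with $p\ge m$. Then
\[
\Bigl\|\sum_{i=1}^m\bar\pi_k(g_i)\otimes\rho_\alpha(g_i)\Bigr\|\le3\sqrt m,
\]
by the choice of $I$ in the coordinates that belong to $\alpha$, and by \eqref{eq:free} in the others. Since $k\in\beta$ and $\bar\pi_k\otimes\pi_k$ has a nonzero invariant vector, the representation $\bar\pi_k\otimes\rho_\beta$ contains $\sigma$. Therefore
\[
tm\le\Bigl\|\sum_{i=1}^m\bar\pi_k(g_i)\otimes\rho_\beta(g_i)\Bigr\|
\le3\sqrt m\,\|S\|_{\cb}+tm/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Take $t$ with $10t<\ve$. Let $\fA$ be a family of continuum many infinite subsets of $I$ with pairwise finite intersections. Assertion (i) follows from Lemma~\ref{lem:close}.

Suppose that (ii) fails for a separable Banach space $X$. Then there is a constant $K$ such that, for uncountably many $\alpha\in\fA$, there are linear maps $R_\alpha\colon A_\alpha\to X$ and $L_\alpha\colon X\to A_\alpha$ of norm at most $K$ with $L_\alpha R_\alpha=\id$. Fix $m$ with $t\sqrt m/6>K^2$, and take $u_1,\ldots,u_r$ from Theorem~\ref{thm:2} for $\delta:=t/(4K^2)$. As $X^{mr}$ is separable, two distinct indices $\alpha$ and $\beta$ among these satisfy
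\[
\|R_\alpha(\rho_\alpha(g_i)\otimes u_j)-R_\beta(\rho_\beta(g_i)\otimes u_j)\|\le t/(4K)
\]
for all $i\le m$ and $j\le r$. The map $T:=L_\beta R_\alpha\colon B_\alpha\otimes D\to B_\beta\otimes D$ has norm at most $K^2$ and satisfies
\[
\|T(\rho_\alpha(g_i)\otimes u_j)-\rho_\beta(g_i)\otimes u_j\|\le t/4.
\]
Hence $\|T[u_j](\rho_\alpha(g_i))-\rho_\beta(g_i)\|\le t/4$ for all $i\le m$ and $j\le r$. Theorem~\ref{thm:2} now gives $S\colon B_\alpha\to B_\beta$ with $\|S\|_{\cb}\le K^2$ and $\|S(\rho_\alpha(g_i))-\rho_\beta(g_i)\|\le t/2$ for $i\le m$. This contradicts Lemma~\ref{lem:far}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Godefroy and Kalton (Theorem~3.1 in \cite{gk}), every separable real Banach space $Y$ is linearly isometric to a complemented subspace of its Lipschitz-free space $\cF(Y)$. The space $\cF(Y)$ is separable, and its isomorphism class depends only on the bi-Lipschitz class of $Y$.

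Thus, if $A_\alpha$ is bi-Lipschitz homeomorphic to $A_\beta$, then it is real-linearly isomorphic to a complemented subspace of $\cF(A_\beta)$. A complex Banach space is complemented in the complexification of its underlying real space. So $A_\alpha$ is isomorphic to a complemented subspace of the complexification of $\cF(A_\beta)$. By (ii), each bi-Lipschitz class contains $A_\alpha$ for at most countably many $\alpha\in\fA$. Hence continuum many classes occur.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}\label{sec:3}
In the next two lemmas, $D$ is any unital $\Cs$-algebra with a tracial state $\tau$, the map $T\colon B\otimes D\to B'\otimes D$ is bounded and linear, and $w\in\cU(D)$. Observe that $T[u]$ does not change when $u$ is multiplied by a scalar of modulus one.

\begin{lem}\label{lem:abel}
Let $b\mapsto z_b\in\cU(D)$ be a representation of a finite abelian group $V$. Then every function $\nu\colon V\to\IC$ satisfies
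\[
\Bigl\|\sum_{b\in V}\nu(b)T[wz_b]\Bigr\|
\le\|T\|\max_{\chi\in\hat V}\Bigl|\sum_{b\in V}\nu(b)\chi(b)\Bigr|.
\]
\end{lem}
\begin{proof}
Write $z_b=\sum_\chi\chi(b)p_\chi$ with projections $p_\chi$ that sum to $1$. The norm of $y_\chi:=\sum_b\nu(b)\overline{\chi(b)}z_b$ is at most the maximum in the statement. Expanding $(wz_b)^*=\sum_\chi\overline{\chi(b)}p_\chi w^*$, one gets
\[
\sum_b\nu(b)T[wz_b](x)
=\sum_\chi(\id\otimes\tau)\bigl(T(x\otimes wy_\chi)(1\otimes p_\chi w^*)\bigr).
\]
The functional $y\mapsto\tau(yp_\chi w^*)=\tau(p_\chi w^*yp_\chi)$ has norm at most $\tau(p_\chi)$, and $\sum_\chi\tau(p_\chi)=1$. The estimate follows.
\end{proof}

\begin{lem}\label{lem:matrix}
Let $\IM_d\subset D$ be a unital matrix subalgebra, and let $v_1,\ldots,v_{d^2}$ be unitaries that form a $\tau$-orthonormal basis of $\IM_d$. Then $S:=d^{-2}\sum_iT[wv_i]$ satisfies $\|S\otimes\id_{\IM_d}\|\le\|T\|$.
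\end{lem}
\begin{proof}
Let $E\colon D\to\IM_d$ be the $\tau$-preserving conditional expectation. Define $R\colon B\otimes\IM_d\to B'\otimes\IM_d$ by
\[
R(y):=(\id\otimes E)\bigl((1\otimes w^*)\,T((1\otimes w)y)\bigr).
\]
Then $\|R\|\le\|T\|$ and $R[v_i]=T[wv_i]$. Write $R$ as a finite sum $\sum_lR_l\otimes\Phi_l$, where $R_l\colon B\to B'$ and $\Phi_l\colon\IM_d\to\IM_d$ are linear. The trace of $\Phi_l$ as a linear operator is $\mathrm{Tr}(\Phi_l)=\sum_i\tau(\Phi_l(v_i)v_i^*)$, and so $S=d^{-2}\sum_l\mathrm{Tr}(\Phi_l)R_l$.

The group $\cU(\IM_d)\times\cU(\IM_d)$ acts irreducibly on $\IM_d$ by left and right multiplication. By Schur's lemma, the Haar average of the conjugates of $\Phi_l$ under this action is $d^{-2}\mathrm{Tr}(\Phi_l)\id$. Therefore
\[
(S\otimes\id)(y)=\iint(1\otimes u^*)\,R\bigl((1\otimes u)y(1\otimes v)\bigr)\,(1\otimes v^*)\,du\,dv,
\]
which has norm at most $\|T\|\|y\|$.
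\end{proof}

We will build a group from layers of larger and larger Pauli groups. Lemma~\ref{lem:abel} will show that the averages over consecutive layers are almost equal, and Lemma~\ref{lem:matrix} that their limit is completely bounded.

Put $V_j:=(\IZ/2\IZ)^{2j}$. There is $j_0$ such that for every $j\ge j_0$ one can find disjoint subsets $\Sigma_j^-,\Sigma_j^+\subset V_j$ with $|\Sigma_j^\pm|=2^{j\pm3}$ and
\begin{equation}\label{eq:bias}
\Bigl|\frac1{|\Sigma_j^\pm|}\sum_{b\in\Sigma_j^\pm}\chi(b)\Bigr|\le2^{-j/3}
\quad\mbox{for every nontrivial }\chi\in\hat V_j.
\end{equation}
To see this, choose a pair of disjoint subsets of these sizes uniformly at random. By Hoeffding's inequality for sampling without replacement (\cite{hoeffding}), each of the inequalities fails with probability at most $2\exp(-2^{j/3-4})$, and there are fewer than $2\cdot4^j$ of them.

For $a,b\in V_j$, define unitaries on $\ell_2V_j$ by $X_a\delta_y:=\delta_{y+a}$ and $Z_b\delta_y:=(-1)^{b\cdot y}\delta_y$. The products $X_aZ_b$ form an orthonormal basis of $\IB(\ell_2V_j)=\IM_{4^j}$. Put $C:=\{\pm1,\pm\sqrt{-1}\}$ and consider the finite groups
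\[
P_j:=\{\zeta X_aZ_b:\zeta\in C,\ a,b\in V_j\}
\quad\mbox{and}\quad
G_j:=\ip{c}\times P_j,
\]
where $c$ has order two. Since $(X_aZ_b)^2=\pm1$, we may choose an element $s(a,b)$ of order two in the coset $CcX_aZ_b\subset G_j$.

Let $\cG$ be the graph whose vertex set is a disjoint union $\bigsqcup_{j\ge j_0}L_j$, $|L_j|=8^j$, and in which every vertex of $L_j$ is joined by one edge to every vertex of $L_{j+1}$. This graph is bipartite. To each $v\in L_j$ we attach a copy $G_v$ of $G_j$. As $|V_j\times\Sigma_j^\pm|=8^{j\pm1}$, we can label the edges from $v$ to $L_{j+1}$ bijectively by $V_j\times\Sigma_j^+$ and, if $j>j_0$, the edges from $v$ to $L_{j-1}$ bijectively by $V_j\times\Sigma_j^-$. If an edge $e$ has label $(a,b)$ at $v$, we put $s_{v,e}:=s(a,b)\in G_v$.

\begin{defn}
Let $\Gamma$ be the quotient of the free product of the groups $G_v$, amalgamated over their common central subgroup $C$, by the relations $s_{v,e}=s_{v',e}$ for all edges $e=\{v,v'\}$ of $\cG$. We write $s_e\in\Gamma$ for the common value.
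\end{defn}

\begin{prop}\label{prop:group}
Every $G_v$ embeds into $\Gamma$, and $\Gamma$ is a countable exact group.
\end{prop}
\begin{proof}
We use the following two results, neither of which assumes local finiteness.
\begin{itemize}
\item (Theorems II.12.28 and III.$\mathcal C$.4.17 in \cite{bh}.) Consider a simple complex of groups over a simply connected piecewise Euclidean $2$-complex with finitely many isometry types of cells. Suppose that, in the local development at each vertex, every injective loop in the link has length at least $2\pi$. Then the local groups embed into their direct limit, and the associated development is CAT(0).
\item (\cite{gn}.) A countable group that acts on a countable finite-dimensional CAT(0) cube complex with exact vertex stabilizers is exact.
\end{itemize}

Let $Y$ be the cone, with apex $o$, over the barycentric subdivision of $\cG$. It has one triangle $(o,e,v)$ for each edge $e$ of $\cG$ and each endpoint $v$ of $e$. We make these triangles congruent Euclidean triangles with angles $\pi/4$, $\pi/2$, $\pi/4$ at $o$, $e$, $v$, respectively. To these three vertices we attach the groups
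\[
C\subset G_e:=C\times\IZ/2\IZ\subset G_v,
\]
where the generator of $\IZ/2\IZ$ is sent to $s_{v,e}$. To every other simplex we attach the smallest of the groups at its vertices. This is a simple complex of groups over $Y$ whose direct limit is $\Gamma$.

We check the links in the local developments. At $o$, the link is the barycentric subdivision of $\cG$. Since $\cG$ is simple and bipartite, each cycle in the link has at least eight edges, of length $\pi/4$ each. At $e$, the link is a cycle of four edges of length $\pi/2$, because $e$ has two endpoints and $[G_e:C]=2$. At $v$, the link is the incidence graph between $G_v/C$ and $\bigsqcup_{e\ni v}G_v/G_e$. This is the barycentric subdivision of the Cayley graph of $G_v/C$ with respect to the involutions $s_{v,e}C$. These involutions are distinct, because $\Sigma_j^+\cap\Sigma_j^-=\emptyset$. They all have nontrivial $\ip{c}$-coordinate. Hence the Cayley graph is simple and bipartite, and again each cycle in the link has at least eight edges of length $\pi/4$.

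It follows that the groups $G_v$ embed into $\Gamma$, and that $\Gamma$ acts with finite stabilizers on the development, which is countable and CAT(0). The four triangles around each vertex of type $e$ form a square, and every triangle lies in exactly one such square. So the development is a CAT(0) square complex, and $\Gamma$ is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $p\in\IC C\subset\Cr\Gamma$ be the central projection on which every $\zeta\in C$ acts as the scalar $\zeta$. It is nonzero by Proposition~\ref{prop:group}. Put $D:=p\,\Cr\Gamma$ and let $\tau$ be the normalized restriction of the canonical trace. Then $D$ is unital, separable, and exact. We regard the elements of $\Gamma$ as unitaries in $D$. For $v\in L_j$, the copy of $P_j$ in $G_v$ spans a unital copy of $\IM_{4^j}$ in $D$.

Let $T\colon B\otimes D\to B'\otimes D$ be bounded. For $v\in L_j$, consider the maps $T[cX_aZ_b]$, with $cX_aZ_b$ taken in $G_v$. Let $T_v$ be their average over $(a,b)\in V_j\times V_j$, and $T_v^\pm$ their average over $V_j\times\Sigma_j^\pm$. By Lemma~\ref{lem:matrix}, the map $S_j:=|L_j|^{-1}\sum_{v\in L_j}T_v$ satisfies
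\begin{equation}\label{eq:level}
\|S_j\otimes\id_{\IM_{4^j}}\|\le\|T\|.
\end{equation}

For each $a\in V_j$, we apply Lemma~\ref{lem:abel} with $w=cX_a$, $z_b=Z_b$, and $\nu$ the difference of the uniform probability measures on $\Sigma_j^\pm$ and $V_j$. Averaging over $a$ and using \eqref{eq:bias}, we obtain
\[
\|T_v^\pm-T_v\|\le2^{-j/3}\|T\|.
\]
On the other hand,
\[
\frac1{|L_j|}\sum_{v\in L_j}T_v^+=\frac1{|L_{j+1}|}\sum_{v'\in L_{j+1}}T_{v'}^-,
\]
because both sides are the average of $T[s_e]$ over the edges $e$ between $L_j$ and $L_{j+1}$. Hence $\|S_j-S_{j+1}\|\le2\cdot2^{-j/3}\|T\|$. The sequence $(S_j)_j$ therefore converges in norm to a map $S$, with
\[
\|S-S_j\|\le2\sum_{l\ge j}2^{-l/3}\|T\|.
\]
For each fixed $n$, the maps $S_j\otimes\id_{\IM_n}$ converge in norm to $S\otimes\id_{\IM_n}$. So \eqref{eq:level} gives $\|S\|_{\cb}\le\|T\|$.

Given $\delta>0$, choose $j\ge j_0$ with $2\sum_{l\ge j}2^{-l/3}\le\delta$. Let $u_1,\ldots,u_r$ list the unitaries $cX_aZ_b\in G_v$ for $v\in L_j$ and $a,b\in V_j$. This list does not depend on $B$, $B'$, or $T$, and $S_j=r^{-1}\sum_iT[u_i]$.
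\end{proof}

\section{Simple examples and further remarks}\label{sec:4}
Conclusion (ii) of Theorem~\ref{thm:1} passes to any algebras that contain the $A_\alpha$ as complemented subspaces. This allows us to get rid of the ideals.

\begin{thm}\label{thm:simple}
In Theorem~\ref{thm:1} and Corollary~\ref{cor}, all the $\Cs$-algebras can be taken simple and purely infinite.
\end{thm}
\begin{proof}
We keep the notation of Section~\ref{sec:2}. Let $\IB(\cH)$ act on $\bigoplus_{n\ge1}\cH^{\otimes n}$ through the first tensor factor, and put $l(\xi)\eta:=\xi\otimes\eta$ for $\xi\in\cH$. Then
\begin{equation}\label{eq:fock}
a\,l(\xi)=l(a\xi)\quad\mbox{and}\quad l(\xi)^*l(\xi')=\ip{\xi',\xi}1.
\end{equation}
The $\Cs$-algebra $\cO_\alpha$ generated by $A_\alpha$ and $l(\cH)$ is the Toeplitz--Pimsner algebra of the $A_\alpha$-correspondence $\cH\otimes A_\alpha$. Kumjian (\cite{kumjian}) proved that this algebra is simple and purely infinite whenever the coefficient algebra is unital and separable, acts faithfully on the separable space $\cH$, and contains no nonzero compact operator. This applies here, since $D$ acts with infinite multiplicity. The algebra $\cO_\emptyset$ is exact because $A_\emptyset$ is (Theorem~4.6.25 in \cite{bo}). Compression to the first summand $\cH$ gives a contractive projection from $\cO_\alpha$ onto $A_\alpha$. It thus suffices to show that $d_{\cb}(\cO_\alpha,\cO_\beta)\le20t$ for all $\alpha,\beta\subset\IN$.

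Fix an orthonormal basis of $\cH$ that is a union of bases of the spaces $\cH_k$. For a possibly empty word $\mu=\mu_1\cdots\mu_n$ in this basis, put $l_\mu:=l(\mu_1)\cdots l(\mu_n)$. By \eqref{eq:fock}, the elements
\[
y=\sum_{\mu,\nu\in W}l_\mu a_{\mu,\nu}l_\nu^*
\]
are dense in $\cO_\alpha$, where $W$ is a finite set of words and $a=[a_{\mu,\nu}]\in\IM_W(A_\alpha)$ has a tail $x$. Take such an element with $\|y\|<1$.

For large $N$, the projection $q:=q_N$ satisfies $ql(\xi)=0$ for every letter $\xi$ that occurs in $W$. Hence $ql_\gamma^*l_{\gamma'}q=\delta_{\gamma,\gamma'}q$ for all words $\gamma,\gamma'$ in these letters. In particular, the row $U:=[l_\mu q]_{\mu\in W}$ is a partial isometry.

The $(\mu,\nu)$ entry of $U^*yU$ is the sum of the terms $ql_\gamma^*a_{\mu',\nu'}l_{\gamma'}q$ over the factorizations $\mu=\mu'\gamma$ and $\nu=\nu'\gamma'$ with $\mu',\nu'\in W$. If $\gamma$ and $\gamma'$ are both empty, this term is $qa_{\mu,\nu}$. If exactly one of them is empty, it is zero, as $q$ is central in $A_\alpha$. If neither is empty, then by \eqref{eq:fock} it is a scalar multiple of $q$, with a scalar that does not depend on $N$. Consequently there is a scalar matrix $z$ such that
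\[
U^*yU=q_N\rho_\alpha(x+z)
\]
for all large $N$. Lemma~\ref{lem:close} gives $\|x+z\|_{\rr}\le\|y\|<1$.

Put $b:=(1-q_N)a+q_N\rho_\beta(x)$ and $y':=\sum_{\mu,\nu}l_\mu b_{\mu,\nu}l_\nu^*\in\cO_\beta$. Since $\rho_\alpha(z)=\rho_\beta(z)$, one has
\[
y-y'=U\,q_N\bigl(\rho_\alpha(x+z)-\rho_\beta(x+z)\bigr)\,U^*.
\]
By Lemma~\ref{lem:close} again, $\|y-y'\|\le10t$ for large $N$. So $y$ is within $20t$ of the unit ball of $\cO_\beta$. The same computation applies to matrices over $\cO_\alpha$, and $\alpha$ and $\beta$ may be interchanged.
\end{proof}

\begin{rem}
By Lemma~\ref{lem:close}, every $A_\alpha$ is an extension of $\Cr\IF\otimes D$ by $J\otimes D$. Hence the biduals $A_\alpha^{**}$ are mutually $*$-isomorphic, and the duals $A_\alpha^*$ are mutually isometric. No invariant of the dual space can tell these algebras apart.
\end{rem}

\begin{rem}
If $\alpha$ is infinite, then $A_\alpha$ is not exact. Indeed, $\|\sum_{i=1}^m\bar\pi_k(g_i)\otimes\rho_\alpha(g_i)\|\ge tm$ for every $k\in\alpha$. For $m>4/t^2$, this is incompatible with \eqref{eq:free} and \eqref{eq:strong} for $E=B_\alpha$. We do not know whether sufficiently close separable $\Cs$-algebras are isomorphic as Banach spaces when both are exact, or when both have the bounded approximation property.
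\end{rem}

\end{document}
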